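\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,booktabs}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gr}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
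\DeclareMathOperator{\re}{Re}
\title{Singularity of stationary measures beyond finite support\\ on even-dimensional hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space of even dimension at least four, with volume entropy $Q$. Consider an irreducible random walk on a non-elementary discrete group of isometries of $X$, whose step probabilities are $O(e^{-\beta d(o,\gamma o)})$ for some $\beta>Q+1$. We prove that its hitting measure is singular, unless the group belongs to one of finitely many conjugacy classes of cocompact lattices. This is false for $\beta=Q$. For finitely supported walks no group has to be excluded. The proof shows that absolute continuity would make a discrete series representation too large to fit in the kernel of a twisted Markov operator.
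\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $X$ be a rank one symmetric space of noncompact type, with maximal sectional curvature $-1$, and let $G$ be the identity component of its isometry group. Fix $o\in X$ with stabilizer $K$, and put $|g|=d(o,go)$. Write $\lambda$ for the $K$-invariant probability measure on $\partial X$, and $Q$ for the exponential growth rate of the volume of balls. Let $\Gamma<G$ be a non-elementary discrete subgroup. A probability measure $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. The $\mu$-walk then converges to $\partial X$, and the law $\nu$ of its limit is the unique $\mu$-stationary probability measure on $\partial X$, see \cite{Kai}. We ask how fast $\mu$ can decay if $\nu$ is absolutely continuous with respect to $\lambda$.

Furstenberg \cite{Fur} and Lyons--Sullivan \cite{LS} showed that a cocompact lattice carries admissible measures with $\nu=\lambda$. See Connell--Muchnik \cite{CM} for more general targets, and J.~Li \cite{LNP} for examples with a small exponential moment. If $\nu=\lambda$, evaluating the stationarity relation at the endpoint of the ray from $o$ through $\gamma o$ gives
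\begin{equation}\label{eq:critical}
 \mu(\gamma)\le e^{-Q|\gamma|}\qquad(\gamma\in\Gamma).
\end{equation}
At the other extreme stands the following problem, formulated in \cite{KLP} and stated here for discrete groups of rank one.

\begin{conjecture}[Kaimanovich--Le Prince]
If $\mu$ has finite support, then $\nu\perp\lambda$.
\end{conjecture}

Groups that are not cocompact were understood first. Guivarc'h and Le Jan \cite{GLJ} treated the modular case, Gekhtman--Tiozzo \cite{GT} all nonuniform lattices of rank one, and Kim--Zimmer \cite{KZ} groups of infinite covolume. For cocompact Fuchsian groups, the conjecture was proved recently by B\'enard \cite{Benard} and independently by Kosenko--Tiozzo \cite{KT}. Bogachev \cite{Bog} extended the second proof to cocompact real hyperbolic lattices with a quasiconvex subgroup of codimension one.

These three cocompact proofs depend on finiteness of the support. In \cite{Benard} it makes a covariance form rational on a torus of characters. In \cite{KT,Bog} it forces the walk to visit a thin set whenever it crosses a wall. Moreover, quaternionic and octonionic lattices have property (T), hence neither nontrivial families of characters nor such walls.

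\medskip
We prove that in even dimensions, for almost every group, singularity already holds when $\mu$ decays slightly faster than \eqref{eq:critical}. Put
\[
 \delta=\tfrac12\ \text{ if $X$ is a real hyperbolic space},\qquad \delta=1\ \text{ otherwise}.
\]

\begin{theorem}\label{thm:main}
Assume that $X$ has even dimension at least $4$. There is a constant $v(X)$ with the following property. Let $\Gamma<G$ be a non-elementary discrete subgroup which is not a cocompact lattice of covolume at most $v(X)$. Let $\mu$ be an admissible probability measure on $\Gamma$ such that
\begin{equation}\label{eq:decay}
 \mu(\gamma)=O(e^{-\beta|\gamma|})
\end{equation}
for some $\beta>Q+\delta$. Then $\nu\perp\lambda$.
\end{theorem}

By Wang's finiteness theorem \cite{Wang}, only finitely many conjugacy classes of groups are excluded. For any other cocompact lattice, the supremum of the exponents $\beta$ compatible with absolute continuity therefore lies in $[Q,Q+\delta]$. The theorem covers all measures with a finite superexponential moment. For those, on a cocompact lattice, it gives the strict inequality $h_\mu<Q\ell_\mu$ between entropy and drift, by \cite[Theorem~4.1]{GT}.

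When the support is finite, an algebraic input removes the exceptions.

\begin{theorem}\label{thm:finite}
Assume that $X$ has even dimension at least $4$. Every finitely supported admissible measure on a non-elementary discrete subgroup of $G$ has singular hitting measure.
\end{theorem}

We do not determine the exact critical exponent in $[Q,Q+\delta]$, and we do not know whether the exceptions in Theorem~\ref{thm:main} are needed. The method relies on the discrete series, so it says nothing about cocompact lattices in odd dimension. It also uses admissibility, which \cite{Benard} does not assume.

\medskip
The \emph{mechanism of the proof} is a count of dimensions. For a finite-dimensional representation $V$ of $G$, a $V$-valued function on $X$ can be measured at the point $go$ by the norm $|g^{-1}\cdot|$. For a suitable $V$, there are harmonic maps that are square-integrable in this sense. They contain a discrete series representation, whose von Neumann dimension over $\Gamma$ is proportional to the covolume. The analogous space of square-integrable maps on $\Gamma$ has dimension $\dim V$, whatever the covolume. We show that absolute continuity forces the first dimension to be at most the second.

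\medskip
\noindent{\bf Detailed summary of the proof.}
Suppose that $\nu\not\perp\lambda$, and let $\Gr$ be the Green function of the walk. In Section~\ref{sec:asymptotics} we show that $\Gamma$ is cocompact and that $\Gr$ behaves at infinity like the Green function of $X$, with an exponentially small error.

In Section~\ref{sec:lifts} we glue $\mu$-harmonic functions with smooth coefficients. Differentiating the coefficients gains one unit in the exponent of decay, and matching first derivatives gains slightly more. This produces kernels $B,F,H$, all decaying faster than $e^{-(Q+\delta)d}$, such that
\begin{equation}\label{eq:idea}
 \Delta B\,\Gr\,F=H .
\end{equation}
Here $\Delta$ is a Laplacian on $X$, and $H$ pairs nontrivially with harmonic functions.

We would like to apply \eqref{eq:idea} to square-integrable $V$-valued functions. The kernels $B,F,H$ decay just fast enough for this, but the series defining $\Gr$ diverges. In Section~\ref{sec:twist} we embed $V$ in a holomorphic family of principal series, in part of which $\Gr$ converges. An identity theorem for von Neumann dimension carries \eqref{eq:idea} back to $V$, up to a defect of dimension at most $\dim V$. In Section~\ref{sec:obstruction} we pair with square-integrable harmonic maps. They annihilate the left side of \eqref{eq:idea} but not the right side, so they fit in the defect. For finite support, a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ} shows that there is no defect at all.

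\paragraph{Relation to earlier work.}
The idea of twisting the problem by a holomorphic family of nonunitary representations comes from \cite{Benard}, where the family consists of characters. Comparing a flux with the Liouville current (Lemma~\ref{lem:flux}) is a version of the first step of \cite{KT}. Von Neumann dimension was brought to this problem by Bogachev \cite{Bog}, for the stabilizer of a wall. Under a superexponential moment, the estimates of \S\ref{subsec:bounds}--\ref{subsec:ratios} follow from \cite{Anc,INO,Gou,BHM,GT}. We prove them directly because we only assume \eqref{eq:decay}.

\paragraph{Conventions and notations.}
We identify $x\in\Gamma$ with $xo$ when measuring distances, and write $|z|=d(o,z)$. The Gromov product at $o$ is $(\cdot|\cdot)$, and $\xi_z$ is the endpoint of a ray from $o$ through $z$. The Poisson kernel and the Liouville kernel are
\[
 P(z,\eta)=e^{Q(2(z|\eta)-|z|)},\qquad \Theta(\xi,\eta)=e^{2Q(\xi|\eta)} .
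\]
Thus $g\lambda=P(go,\cdot)\lambda$. The boundary carries a $K$-invariant horizontal distribution, which is the whole tangent bundle in the real case. Its Carnot--Carath\'eodory distance is comparable to $e^{-(\xi|\eta)}$, and balls of radius $r$ have measure comparable to $r^Q$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ allow constants depending on $\Gamma$ and $\mu$. We write $\dim_\Gamma$ for von Neumann dimension \cite{Luck}, with $\dim_\Gamma\ell^2(\Gamma)=1$.

\section{Absolute continuity forces Riemannian asymptotics}\label{sec:asymptotics}

In this section $X$ is any rank one space, $\Gamma$ is non-elementary and discrete, and $\mu$ is admissible and satisfies \eqref{eq:decay} for some $\beta>Q$. We assume $\nu\not\perp\lambda$. The absolutely continuous part of $\nu$ is stationary, so $\nu=\varphi\lambda$ by uniqueness. The density of $x\nu$ at $\eta$ is
\[
 h_\eta(x)=\varphi(x^{-1}\eta)P(x,\eta).
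\]
For almost every $\eta$ this function is $\mu$-harmonic, that is, $h_\eta(x)=\sum_y\mu(x^{-1}y)h_\eta(y)$. Put $\Gr(x,y)=\Gr(x^{-1}y)=\sum_{n\geq0}\mu^{*n}(x^{-1}y)$. The walk started at $x$ hits $y$ with probability $\Gr(x,y)/\Gr(e)>0$. This gives the Harnack inequalities
\begin{equation}\label{eq:harnack}
 h_\eta(x)\gtrsim\Gr(x,y)h_\eta(y),\qquad \Gr(e,y)\gtrsim\Gr(e,x)\Gr(x,y).
\end{equation}
In particular $\varphi(\gamma\,\cdot)$ is comparable to $\varphi$ for each fixed $\gamma$. Objects attached to the reflected measure $\check\mu(\gamma)=\mu(\gamma^{-1})$ carry a check.

\subsection{Sums over the orbit}
Given $\zeta\in X\cup\partial X$, attach to $y\in\Gamma$ the coordinates $m=(y|\zeta)$ and $a=|y|-m$. The point $y$ lies within $a+O(1)$ of the point at distance $m$ on the geodesic from $o$ to $\zeta$. Hence $O(e^{Qa})$ elements share the same integer parts of $m$ and $a$. We have $P(y,\zeta)=e^{Q(m-a)}$ if $\zeta\in\partial X$, and $d(y,\zeta)=|\zeta|-m+a$ if $\zeta\in X$.

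\begin{lemma}\label{lem:sums}
Let $b>Q$. Uniformly in $x,z\in X$, $\eta\in\partial X$ and $R\ge0$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{y:\,d(x,y)\ge R}e^{-bd(x,y)}P(y,\eta)\lesssim e^{-(b-Q)R}P(x,\eta)$.
\item $\sum_ye^{-bd(x,y)}e^{-b'd(y,z)}\lesssim e^{-b'd(x,z)}$ for fixed $0\le b'<b$.
\item For $\theta>Q/2$, the kernel $e^{-\theta d(x,y)}$ is bounded on $\ell^2(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The count above holds for every translate of the orbit, so we may take $x=o$. The first two sums are then bounded by $\sum_{m+a\ge R}e^{-(b-Q)m-ba}$ and $e^{-b'|z|}\sum e^{-(b-b')m-(b+b'-Q)a}$. For (c), use Schur's test with $P(\cdot,\eta)^{1/2}$, which leads to $\sum e^{-(\theta-Q/2)(m+a)}$.
\end{proof}

\subsection{Two-sided bounds}\label{subsec:bounds}
Put $\Sh(x)=\{\eta:(x|\eta)\ge|x|-D\}$, so that $x^{-1}\Sh(x)=\{\eta:(x^{-1}|\eta)\le D\}$. Since $\nu$, $\check\nu$ and $\lambda$ have no atoms, we can fix $D$ so that this last set has measure at least $3/4$ for all three measures and all $x$. We have $\lambda(\Sh(x))\asymp e^{-Q|x|}$.

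We will use Fatou's theorem \cite{Kor} in the following form. If $E\subseteq\partial X$ is measurable, then for almost every $\eta\in E$ we have $\lambda(x^{-1}E)\to1$ as $x\to\eta$ at bounded distance from the ray $[o,\eta)$.

\begin{lemma}\label{lem:upper}
The density $\varphi$ is bounded, and $\Gr(x)\lesssim e^{-Q|x|}$.
\end{lemma}
\begin{proof}
Choose $C_1$ such that $E=\{\varphi\le C_1\}$ has $\nu(E)\geq3/4$. Call $x$ $\varepsilon$-good if $\lambda(x^{-1}E)>1-\varepsilon$. Let $(Z_n)$ be the walk and $\xi$ its limit. The point $Z_n^{-1}\xi$ has law $\nu$ and is independent of $Z_n$, so $\xi\in E\cap\Sh(Z_n)$ with probability at least $1/2$. By Fatou's theorem, $Z_n$ is $\varepsilon$-good with probability at least $1/3$ for large $n$. Since $\mu$ has a finite first moment, there is $C$ with $\mathbb P(|Z_n|>Cn)\le1/12$ for all $n$.

Given $\varepsilon$ and $R$, it follows that for large $n$ the sum of $\Gr(x)$ over $\varepsilon$-good $x$ with $R\le|x|\le Cn$ is at least $n/5$. On the other hand $\sum_{|x|\le Cn}e^{-Q|x|}\lesssim n$. We thus find $c>0$ and a sequence $x_n\to\infty$ such that $x_n$ is $2^{-n}$-good and $\Gr(x_n)\ge ce^{-Q|x_n|}$. We may assume $x_n^{-1}o\to\zeta\in\partial X$.

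For almost every $\eta$ and all large $n$ we have $x_n\eta\in E$. Then \eqref{eq:harnack} gives
\[
 C_1\ge h_{x_n\eta}(e)\gtrsim\Gr(x_n)h_{x_n\eta}(x_n)=\frac{\Gr(x_n)\varphi(\eta)}{P(x_n^{-1},\eta)}\gtrsim\varphi(\eta)e^{-2Q(x_n^{-1}|\eta)} .
\]
So $\varphi$ is bounded away from $\zeta$. Translating by an element that moves $\zeta$, it is bounded everywhere. Finally, $\nu\gtrsim\Gr(x)\,x\nu$ by \eqref{eq:harnack}. Evaluate this on $\Sh(x)$.
\end{proof}

\begin{lemma}\label{lem:twosided}
The group $\Gamma$ is cocompact, $\varphi\asymp1$, and $\Gr(x)\asymp e^{-Q|x|}$. Moreover $\check\nu=\check\varphi\lambda$ with $\check\varphi\asymp1$.
\end{lemma}
\begin{proof}
Fix $\eta$ such that $h_\eta$ is $\mu$-harmonic and $O(P(\cdot,\eta))$. Let $z$ be the point at distance $n$ on $[o,\eta)$, and put $\Omega=\{x\in\Gamma:(x|\eta)\le n\}$. In the coordinates attached to $\eta$ we have $\Gr(x)h_\eta(x)\lesssim e^{-2Qa}$, which is summable over $\Omega$. So the remainder tends to zero when we iterate harmonicity until the first exit from $\Omega$, and
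\[
 \varphi(\eta)\le\sum_{x\in\Omega}J(x),\qquad J(x)=\Gr(x)\sum_{y\notin\Omega}\mu(x^{-1}y)h_\eta(y).
\]
Clearly $J(x)\le\Gr(x)h_\eta(x)\lesssim e^{-2Qa}$. If $n-m$ exceeds a constant, the geodesic from $x$ to any $y\notin\Omega$ passes near $z$. Lemma~\ref{lem:sums}(a) then gives
\[
 J(x)\lesssim e^{-Q|x|}e^{-\beta d(x,z)}P(z,\eta)\lesssim e^{-(\beta-Q)(n-m)-(Q+\beta)a},
\]
because $d(x,z)=n-m+a+O(1)$. Summing these bounds, we get $\varepsilon>0$ such that
\begin{equation}\label{eq:near}
 \varphi(\eta)\le\sum_{d(x,z)<R}\Gr(x)h_\eta(x)+O(e^{-\varepsilon R})\qquad\text{for all }z\in[o,\eta),\ R>0 .
\end{equation}

Take $t>0$ such that $E=\{\varphi\ge t\}$ has positive measure, discard a null set, and fix $R$ so that the error in \eqref{eq:near} is below $t/2$. Rays from $o$ to points of $E$ then stay within $R$ of $\Gamma o$. By Fatou's theorem there are $x_n\to\infty$ with $\lambda(x_n^{-1}E)>1-2^{-n}$ and $x_n^{-1}o\to\zeta$. Hence almost every geodesic issuing from $\zeta$ stays within $R$ of $\Gamma o$. These geodesics fill a dense subset of $X$, so $\Gamma$ is cocompact.

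For $\eta\in E\cap\Sh(x)$, inequalities \eqref{eq:near} and \eqref{eq:harnack} give
\begin{equation}\label{eq:lower}
 \Gr(x)e^{Q|x|}\cdot\varphi(x^{-1}\eta)\gtrsim1 .
\end{equation}
Both factors are bounded above, so both are bounded below. Taking $x=x_n$ shows that $\varphi\gtrsim1$ almost everywhere on the nonempty open set $\{(\zeta|\cdot)<D\}$. Finitely many translates of this set cover $\partial X$, so $\varphi\asymp1$. We may now take $E$ conull, and \eqref{eq:lower} gives $\Gr(x)\gtrsim e^{-Q|x|}$ for all $x$.

Finally, $\check\nu(\Sh(x))\gtrsim\Gr(x^{-1})\gtrsim\lambda(\Sh(x))$ for all $x$. By Lebesgue differentiation $\check\nu$ is not singular, so everything above applies to $\check\mu$.
\end{proof}

\subsection{Ratios of harmonic functions}\label{subsec:ratios}

\begin{lemma}\label{lem:ratio}
There is $\alpha\in(0,1]$ such that the following holds for almost every $(\eta,\eta')$. Uniformly for $\xi_x$ in a compact subset of $\partial X\smallsetminus\{\eta,\eta'\}$,
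\[
 \frac{h_{\eta'}(x)}{h_\eta(x)}=\frac{\Theta(\xi_x,\eta')}{\Theta(\xi_x,\eta)}+O(e^{-\alpha|x|}).
\]
\end{lemma}
\begin{proof}
Put $q=h_{\eta'}/h_\eta$ and $\varepsilon=\beta-Q$. Let $\xi$ lie in the compact set. Put $U_j=\{x:(x|\xi)\ge j\}$, and choose $z_j\in\Gamma$ at bounded distance from the point at distance $j$ on $[o,\xi)$. For some $j_0$ depending on the compact set, $h_\eta(x)\asymp h_{\eta'}(x)\asymp e^{-Q|x|}$ on $U_{j_0}$. For $j\ge j_0$, let $\omega_j$ be the oscillation of $q$ on $U_j$.

Consider the Markov chain $(Y_n)$ with transitions $\mu(x^{-1}y)h_\eta(y)/h_\eta(x)$. By Lemma~\ref{lem:twosided}, its probability of hitting $y$ from $x$ is comparable to $e^{-2Q\,d(y,[x,\eta))}$. So it hits $z_{j+\ell}$ with probability $\gtrsim1$ from any point of $U_{j+2\ell}$, and with probability $O(e^{-2Q\ell})$ from any point outside $U_j$. Fix $\ell$ large. Then from $U_{j+2\ell}$ the chain hits $z_{j+\ell}$ before leaving $U_j$ with probability at least some $c>0$.

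Next, for $x\in U_j$ and $m$ large, the probability that the chain exits $U_j$ at a point outside $U_{j-m}$ is at most
\begin{equation}\label{eq:overshoot}
 \sum_{x'\in U_j,\ y\notin U_{j-m}}\Gr(x,x')\mu(x'^{-1}y)\frac{h_\eta(y)}{h_\eta(x)}\lesssim e^{-Qd(x,z_j)}e^{-\varepsilon m}\frac{P(z_j,\eta)}{P(x,\eta)}\lesssim e^{-\varepsilon m}.
\end{equation}
Indeed $[x',y]$ passes near $z_j$ and $d(z_j,y)\ge m-O(1)$, so Lemma~\ref{lem:sums}(a),(b) applies. The same bound holds for the chain attached to $\eta'$.

Stop at the first time $\tau$ when the chain hits $z_{j+\ell}$ or leaves $U_j$. For both chains $\tau$ is finite, as their Green functions are summable on $U_j$. Hence $q(x)=\mathbb E_xq(Y_\tau)$. The part of this expectation where $Y_\tau\notin U_{j_0}$ equals $q(x)$ times the probability of the same event for the second chain, so it is $O(e^{-\varepsilon j})$. For two starting points in $U_{j+2\ell}$, the laws of $Y_\tau$ share the mass $c$ at $z_{j+\ell}$. Therefore, for any large $m_0$ and $j\ge j_0+m_0$,
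\[
 \omega_{j+2\ell}\le(1-c)\,\omega_{j-m_0}+C\sum_{m_0\le m<j-j_0}e^{-\varepsilon m}\omega_{j-m-1}+O(e^{-\varepsilon j}).
\]
Here $c,C,\ell$ do not depend on the compact set. Choose $m_0$, then $\alpha<\min(1,\varepsilon/2)$, so that
\[
 (1-c)e^{\alpha(2\ell+m_0)}+C\sum_{m\ge m_0}e^{-\varepsilon m+\alpha(2\ell+m+1)}<1 .
\]
Induction gives $\omega_j\lesssim e^{-\alpha j}$. Thus $q$ extends continuously to $\partial X\smallsetminus\{\eta,\eta'\}$, and $q(x)=q(\xi_x)+O(e^{-\alpha|x|})$.

It remains to identify the limit. We have $P(x,\eta')/P(x,\eta)\to\Theta(\xi,\eta')/\Theta(\xi,\eta)$ as $x\to\xi$. So the limit
\[
 f(\xi,\eta,\eta')=\lim_{x\to\xi}\log\frac{\varphi(x^{-1}\eta')}{\varphi(x^{-1}\eta)}
\]
exists. It is bounded and $\Gamma$-invariant, and $f(\xi,\eta,\eta'')=f(\xi,\eta,\eta')+f(\xi,\eta',\eta'')$. Its essential supremum in the last variable is constant, because $\Gamma$ is ergodic on $\partial X\times\partial X$. The additivity relation then gives $f=0$ almost everywhere, and we conclude by continuity in $\xi$.
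\end{proof}

\subsection{The flux between two boundary points}
For a bounded function $\chi$ on $\Gamma$, put
\[
 W_\chi(\xi,\eta)=\sum_{x,y}\check h_\xi(x)\,\mu(x^{-1}y)\,h_\eta(y)\,\bigl(\chi(y)-\chi(x)\bigr).
\]
A function $\chi$ on $\partial X$ is viewed on $\Gamma$ through $x\mapsto\chi(\xi_x)$.

\begin{lemma}\label{lem:flux}
There is a constant $c_0$ such that, for almost every $(\xi,\eta)$ and every $\chi\in C^\infty(\partial X)$ vanishing near $\xi$, the series converges absolutely and
\[
 W_\chi(\xi,\eta)=c_0\,\chi(\eta)\,\Theta(\xi,\eta).
\]
\end{lemma}
\begin{proof}
If $\sum_x|\chi|\check h_\xi h_\eta<\infty$, harmonicity shows that the series converges absolutely and $W_\chi=0$. This applies when $\chi$ vanishes near $\xi$ and $|\chi(x)|\lesssim e^{-(x|\eta)}$.

Now let $\chi_0$ equal $0$ near $\xi$ and $1$ near $\eta$. Take small neighborhoods of these two points. The function $\check h_\xi h_\eta$ is summable outside them, which controls all terms with $x$ or $y$ outside. If $x$ and $y$ lie in different neighborhoods, then $d(x,y)\geq|x|+|y|-O(1)$, and Lemma~\ref{lem:sums}(a) controls those terms. So $W_{\chi_0}$ converges absolutely.

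By the first paragraph, its value $W(\xi,\eta)$ does not depend on $\chi_0$, and $W_\chi=\chi(\eta)W$ for $\chi$ as in the statement. Replacing $(\xi,\eta)$ by $(\gamma\xi,\gamma\eta)$ multiplies both $W$ and $\Theta$ by $P(\gamma,\gamma\xi)P(\gamma,\gamma\eta)$. Hence $W/\Theta$ is constant by ergodicity.
\end{proof}

\section{Recovering the Laplacian from the random walk}\label{sec:lifts}

We keep the assumptions of Section~\ref{sec:asymptotics}, and now suppose $\beta>Q+\delta$. Having fixed $\alpha$, we decrease $\beta$ if necessary so that $\beta\le Q+1+\alpha$. A function or kernel is called \emph{fast} if it is $O(e^{-bd})$ for some $b>Q+\delta$, where $d$ is the distance to $o$ or the distance between its two variables. Let $\cR$ be the set of fast functions on $\Gamma$. It is a convolution algebra by Lemma~\ref{lem:sums}(b), and it contains $\mu$. We write
\[
 \Delta_\mu u(x)=u(x)-\sum_y\mu(x^{-1}y)u(y).
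\]

\subsection{Gluing harmonic functions}

\begin{lemma}\label{lem:jets}
There are points $\eta_1,\dots,\eta_J\in\partial X$ and first order differential operators $\psi\mapsto c_j$ on $C^\infty(\partial X)$, the $j$-th one vanishing near $\eta_j$, such that
\begin{equation}\label{eq:jets}
 \Bigl|\psi(\xi')-\sum_jc_j(\xi)\Theta(\xi',\eta_j)\Bigr|\lesssim\norm\psi_{C^2}\,e^{-2(\xi|\xi')}
\end{equation}
for $\xi'$ close to $\xi$. The tuple $(\eta_j)$ can be chosen in any conull set.
\end{lemma}
\begin{proof}
Fix $\xi$, and consider the value and the horizontal derivative at $\xi$ of the functions $\Theta(\cdot,\eta)$, $\eta\ne\xi$. Their span is invariant under the stabilizer of $\xi$ in $K$, which acts irreducibly and nontrivially on the horizontal space. The values are nonzero. The derivatives are not all zero, since otherwise, by symmetry and Chow's theorem, $\Theta(\cdot,\eta)$ would be constant. So the span consists of all horizontal $1$-jets.

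Spanning is an open condition on $\xi$ and on the chosen points. By compactness and a partition of unity, we find $\eta_j$ and $c_j$ such that $\psi-\sum_jc_j(\xi)\Theta(\cdot,\eta_j)$ has zero horizontal $1$-jet at $\xi$, for all $\xi$. Taylor's formula gives \eqref{eq:jets}.
\end{proof}

Choose the $\eta_j$ so that Lemma~\ref{lem:ratio} holds for each pair of them. To $\psi\in C^\infty(\partial X)$ we associate
\[
 u^\xi=\sum_jc_j(\xi)\,h_{\eta_j},\qquad u(x)=u^{\xi_x}(x),\qquad F=\Delta_\mu u .
\]
Each $u^\xi$ is $\mu$-harmonic, and $|u(x)|\lesssim e^{-Q|x|}$.

\begin{lemma}\label{lem:glue}
Let $Q<b\le Q+1+\alpha$. For $z\in X$,
\[
 \sum_ye^{-bd(z,y)}\,|u(y)-u^{\xi_z}(y)|\lesssim\norm\psi_{C^2}(1+|z|)\,e^{-b|z|}.
\]
In particular $F$ is fast, and $u(x)=\sum_y\Gr(x,y)F(y)$.
\end{lemma}
\begin{proof}
Normalize $\norm\psi_{C^2}=1$, and use the coordinates $m,a$ attached to $z$. Suppose that $m$ exceeds a large constant. Then $\xi_y$ and $\xi_z$ are at distance $O(e^{-m})$, and only those $j$ with $\eta_j$ far from both contribute. For these, Lemma~\ref{lem:ratio} gives
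\[
 h_{\eta_j}(y)=A(y)\bigl(\Theta(\xi_y,\eta_j)+O(e^{-\alpha|y|})\bigr),
\]
where $A(y)\asymp e^{-Q|y|}$ does not depend on $j$. Since $c_j(\xi_y)-c_j(\xi_z)=O(e^{-m})$, estimate \eqref{eq:jets} yields
\begin{equation}\label{eq:point}
\begin{split}
 u(y)-u^{\xi_z}(y)&=A(y)\Bigl(\psi(\xi_y)-\sum_jc_j(\xi_z)\Theta(\xi_y,\eta_j)+O(e^{-m-\alpha|y|})\Bigr)\\
 &=O\bigl(e^{-Q|y|-(1+\alpha)m}\bigr).
\end{split}
\end{equation}
These $y$ contribute at most a constant times $e^{-b|z|}\sum_{m\le|z|}\sum_ae^{(b-Q-1-\alpha)m-ba}$, which is acceptable. For bounded $m$, we have $d(z,y)\geq|z|+|y|-O(1)$ and $|u(y)|+|u^{\xi_z}(y)|\lesssim\sum_jP(y,\eta_j)$. By Lemma~\ref{lem:sums}(a), these $y$ contribute $O(e^{-b|z|})$.

Now $F(x)=\Delta_\mu(u-u^{\xi_x})(x)$, so the case $b=\beta$ shows that $F$ is fast. Finally $u\in\ell^2(\Gamma)$, and $\Gr$ is the inverse of $\Delta_\mu$ on that space by Lemma~\ref{lem:sums}(c).
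\end{proof}

\subsection{From the group to the symmetric space}

\begin{lemma}\label{lem:B}
There is a fast measurable $\Gamma$-invariant kernel $B$ on $X\times\Gamma$ such that, for almost every $\eta$,
\begin{equation}\label{eq:B}
 \sum_yB(z,y)h_\eta(y)=P(z,\eta)\qquad\text{for all }z\in X\text{ with trivial stabilizer in }\Gamma.
\end{equation}
\end{lemma}
\begin{proof}
Apply the previous subsection to $\check\mu$, with generic points $\xi_i$ and coefficients $\check c_i$. We obtain $\check u$ and a fast function $\check F$, with
\[
 \check F(y)=\sum_i\sum_x\check h_{\xi_i}(x)\mu(x^{-1}y)\bigl(\check c_i(y)-\check c_i(x)\bigr).
\]
By Lemma~\ref{lem:flux} and \eqref{eq:jets}, for $\eta$ in a conull set independent of $\psi$,
\begin{equation}\label{eq:neumann}
 \sum_y\check F(y)h_\eta(y)=c_0\sum_i\check c_i(\eta)\Theta(\xi_i,\eta)=c_0\,\psi(\eta).
\end{equation}

We check that $c_0\ne0$. Take $\psi=1$. Integrating \eqref{eq:neumann} gives $\sum\check F=c_0$. By Lemma~\ref{lem:ratio}, there is $c>0$ with $\check u\ge c\,\Gr$ outside a finite set. For a finite set $S\subset\Gamma$, let $g_S(y)$ be the probability of never returning to $S$ from $y\in S$, and put $g_S=0$ off $S$. Then $\sum_y\Gr(x,y)g_S(y)$ is the probability of hitting $S$ from $x$. As $S\uparrow\Gamma$, this tends to $1$, while $g_S\to0$ pointwise. Since $\check u(y)=\sum_x\check F(x)\Gr(x,y)$, we get
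\[
 c_0=\lim_S\sum_y\check u(y)g_S(y)\ge c .
\]

For $z$ in a bounded measurable fundamental domain of the set where $\Gamma$ acts freely, let $B(z,\cdot)$ be the function $\check F$ attached to $\psi=P(z,\cdot)/c_0$. Extend $B$ by invariance, and by zero on the remaining null set. Under $\gamma\in\Gamma$, both sides of \eqref{eq:B} are multiplied by $P(\gamma,\gamma\eta)$, which proves the lemma.
\end{proof}

From now on the $\eta_j$ are also taken in the conull set of this lemma. Write $Bu(z)=\sum_yB(z,y)u(y)$. For a function $w$ on $X$, let $\Delta w(z)$ be $w(z)$ minus the mean of $w$ over the unit ball around $z$. This operator is symmetric and annihilates harmonic functions. Put
\[
 H_\psi=\Delta Bu .
\]

\begin{proposition}\label{prop:H}
The function $H_\psi$ is fast. There is $c_1>0$ such that, for every $\psi\in C^\infty(\partial X)$ and every harmonic function $w$ on $X$ with continuous boundary values $f$,
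\[
 \int_XwH_\psi=c_1\int_{\partial X}f\psi\dd\lambda .
\]
\end{proposition}
\begin{proof}
Put $U^\xi=\sum_jc_j(\xi)P(\cdot,\eta_j)$ and $U(z)=U^{\xi_z}(z)$. By \eqref{eq:B} we have $Bu^\xi=U^\xi$ almost everywhere. So $Bu(z)-U(z)=B(u-u^{\xi_z})(z)$ is fast by Lemma~\ref{lem:glue}.

When $\xi_z$ stays away from $\eta$, we have $P(z,\eta)=e^{-Q|z|}\bigl(\Theta(\xi_z,\eta)+O(e^{-|z|})\bigr)$. Thus \eqref{eq:point} holds for $U$ as well, and $\Delta U(z)=\Delta(U-U^{\xi_z})(z)$ is fast. Hence $H_\psi$ is fast.

Since $Bu-U$ is integrable and $w$ is bounded and harmonic, $\int wH_\psi=\int w\Delta U$. Let $\sigma(z,z')$ be the kernel of the mean over unit balls. By antisymmetry,
\[
 \int_{|z|\le R}w\Delta U=\iint_{|z|\le R<|z'|}\sigma(z,z')\bigl(U(z)w(z')-w(z)U(z')\bigr).
\]
We have $U(z)=e^{-Q|z|}(\psi(\xi_z)+o(1))$ and $w(z)=f(\xi_z)+o(1)$. By $K$-invariance, the right side equals $c_R\int f\psi\dd\lambda+o(1)$, where
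\[
 c_R=\iint_{|z|\le R<|z'|}\sigma(z,z')\bigl(e^{-Q|z|}-e^{-Q|z'|}\bigr)\asymp1 .
\]
Take for $c_1$ a limit point of $c_R$ as $R\to\infty$.
\end{proof}

\section{Twisting by a finite-dimensional representation}\label{sec:twist}

We now assume that $\dim X$ is even and at least $4$, so that $Q\ge3$. Let $MAN$ be a minimal parabolic subgroup, and write $A=\{a_t\}$ with $d(o,a_to)=|t|$. The weights of a representation under $A$ are viewed as real numbers. Those of $\mathfrak n$ are $1$ and possibly $2$. Put
\[
 k=Q/2+\delta .
\]
Finite-dimensional representations are equipped with $K$-invariant inner products.

\subsection{Square-integrable harmonic maps}\label{subsec:discrete}
For such a representation $W$, let $L^2_W$ be the space of maps $w:X\to W$ with $\int_G|g^{-1}w(go)|^2\dd g<\infty$. The group $G$ acts on it unitarily by $(g\cdot w)(z)=g\,w(g^{-1}z)$.

\begin{lemma}\label{lem:discrete}
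There are an irreducible finite-dimensional representation $W$ of $G$, with largest $A$-weight $k$, and a nonzero harmonic map $w_0\in L^2_W$ with continuous boundary values. The closed $G$-span $\cD$ of $w_0$ is irreducible.
\end{lemma}
\begin{proof}
Take a Cartan subalgebra containing $\mathfrak a$, and positive roots containing those of $\mathfrak n$. Let $\rho$ and $\rho_{\mathfrak n}$ be the half-sums of the positive roots and of the roots of $\mathfrak n$. As $\dim\mathfrak n$ is odd, $\mathfrak n$ has a real root $\beta_0$, whose $A$-weight is $2\delta$. In the standard coordinates, define $\Lambda$ as follows.
\[
\begin{array}{lccll}
\toprule
\mathfrak g&Q&\beta_0&\Lambda&\rho'=\Lambda+\rho-2\rho_{\mathfrak n}\\
\midrule
\mathfrak{so}(2n,1)&2n-1&e_1&(n,1,\dots,1)&(\frac12,n-\frac12,\dots,\frac32)\\[2pt]
\mathfrak{su}(n,1)&2n&e_1-e_{n+1}&(n,-1,\dots,-1)&(\frac n2,\frac n2-2,\dots,-\frac n2,\frac n2-1)\\[2pt]
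\mathfrak{sp}(n,1)&4n+2&e_1+e_2&(2n+1,1,0,\dots,0)&(n+1,-n,n-1,\dots,1)\\[2pt]
\mathfrak f_{4(-20)}&22&e_1&(6,3,1,1)&(\frac12,\frac{11}2,\frac52,\frac32)\\
\bottomrule
\end{array}
\]
In each case $\Lambda$ is dominant, lies in the root lattice and has $A$-weight $k$, and $\rho'$ is conjugate to $\rho$ under the Weyl group. Let $W$ have highest weight $\Lambda$. Let $I$ be the space of $K$-finite maps $f:G\to W^N$ with $f(gp)=p^{-1}f(g)$ for $p\in MAN$. This is the principal series with $M$-type $W^N$ and normalized parameter $k-Q/2=\delta$. Its infinitesimal character is $\rho'$.

The module $I$ contains a discrete series. This is part of the known structure of these modules \cite{BS}, and we recall a short argument. By \cite[III.3.3]{BW}, the $(\mathfrak g,K)$-cohomology of $I$ is nonzero exactly in degrees $l$ and $l+1$, where $l$ counts the roots of $\mathfrak n$ that are positive on $\rho'$. The series with the same $M$-type and parameter $-\delta$ has the same character as $I$. It corresponds to reflecting $\rho'$ in $\beta_0$, which replaces $l$ by $\dim\mathfrak n-l\ne l$. The two modules are not isomorphic, so $I$ is reducible.

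By the Langlands classification \cite[IV.4]{BW}, an irreducible submodule $I_0$ of $I$ is either tempered or a Langlands quotient with parameter in $(0,\delta)$. But the $A$-weight of any conjugate of $\rho$ is a nonzero integer multiple of $\delta$. This excludes the second case, and also all constituents of unitary principal series. So $I_0$ is a discrete series.

For $0\ne f\in I_0$, the formula $gMAN\mapsto gf(g)$ defines a smooth map $\partial X\to W$. Let $w_0$ be its Poisson integral. The coordinates of $g^{-1}w_0(go)$ are $K$-finite matrix coefficients of $I_0$, so they are square-integrable. The map $f\mapsto w_0$ is injective and $(\mathfrak g,K)$-equivariant, so $\cD$ is the unitary completion of $I_0$.
\end{proof}

If $\Gamma$ is cocompact, the formula of Atiyah and Schmid \cite{AS} gives
\begin{equation}\label{eq:AS}
 \dim_\Gamma\cD=c(X)\vol(\Gamma\backslash X),
\end{equation}
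where $c(X)>0$ is the formal degree of $\cD$.

Put $V=W^*$, whose largest $A$-weight is also $k$. Let $\ell^2_V$ be the space of maps $v:\Gamma\to V$ with $\sum_x|x^{-1}v(x)|^2<\infty$. The map $v\mapsto(x^{-1}v(x))_x$ identifies it with $\ell^2(\Gamma)\otimes V$, so $\dim_\Gamma\ell^2_V=\dim V$. A function $a\in\cR$ acts on it by
\[
 av(x)=\sum_\gamma a(\gamma)v(x\gamma).
\]
This operator is bounded by Lemma~\ref{lem:sums}(c), because $\gamma$ acts on $V$ with norm $O(e^{k|\gamma|})$ and $Q+\delta-k=Q/2$. The Green function does not decay fast enough to act in this way. The goal of the section is the following substitute.

\begin{proposition}\label{prop:twist}
Let $F_1,\dots,F_s\in\cR$. Let $\cS$ be the set of $(p,v_1,\dots,v_s)\in(\ell^2_V)^{s+1}$ such that
\[
 Ep=\sum_iH_iv_i
\]
for all $E,H_1,\dots,H_s\in\cR$ satisfying $E*\Gr*F_i=H_i$ for every $i$. Then $\dim_\Gamma\cS\ge s\dim V$.

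More precisely, there are $n\ge1$ and $F_i'\in\cR$ such that the elements of $\cS$ satisfying $(\one_e-\mu^{*n})p=\sum_iF_i'v_i$ already form a module of dimension at least $s\dim V$.
\end{proposition}

\subsection{Deforming the representation}
The group $a_t$ acts on $V_-=V/\mathfrak nV$ by $e^{-kt}$. For $\kappa\in\C$, consider the smooth maps $f:G\to V_-$ with
\[
 f(gma_tn)=e^{\kappa t}m^{-1}f(g).
\]
Restriction to $K$ identifies them with a space that does not depend on $\kappa$. Let $\norm f_j$ be the supremum on $K$ of the horizontal derivatives of $f$ of order at most $j$. Let $\cB$ be the completion for $\norm\cdot_2$, and let $\pi_\kappa$ be the action of $G$ on $\cB$ by left translation.

The operator $\pi_\kappa(g)$ is $\pi_k(g)$ followed by multiplication by the exponential of $\kappa-k$ times a smooth function. So it is entire in $\kappa$. The maps $f_v(g)=g^{-1}v\bmod\mathfrak nV$ embed $V$ in $\cB$ as a subrepresentation of $\pi_k$.

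\begin{lemma}\label{lem:family}
For $\kappa$ in a bounded subset of $\{\re\kappa\ge1\}$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\norm{\pi_\kappa(g)f}_2\lesssim e^{\re\kappa\,|g|}\norm f_2$.
\item $\norm{\pi_\kappa(g)f}_2\le C_0\,e^{|\re\kappa-2|\,|g|}\norm f_2+C_g\norm f_1$, with $C_0$ independent of $g$.
\item For each $\varepsilon>0$ there is a finite rank operator $\Pi$ on $\cB$, of norm at most $1$, with $\norm{f-\Pi f}_1\le\varepsilon\norm f_2$.
\item The distance from $\pi_k(g)f$ to $V$ for the norm $\norm\cdot_0$ is $O(e^{(k-1)|g|}\norm f_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $r=|g|$. For $x\in K$, write $g^{-1}x=x'a_tn$ with $x'\in K$. Then $d(o,a_tno)=r$. This gives $|t|\le r$ and $|n|\lesssim e^{(r-t)/2}$, where $|n|$ is a homogeneous norm on $N$.

Let $R_Y$ be the derivative on the right along $Y\in\mathfrak g$. It commutes with $\pi_\kappa$. For $Y$ of weight $-1$, these operators agree on $K$ with the horizontal derivatives, up to terms of lower order. We have
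\[
 R_YR_{Y'}f(x'a_tn)=R_{\Ad(n)Y}R_{\Ad(n)Y'}f(x'a_t).
\]
Here $\Ad(n)Y-Y$ lies in $\mathfrak m+\mathfrak a+\mathfrak n$, and its component of weight $j\geq0$ is $O(|n|^{j+1})$. The subalgebra $\mathfrak m+\mathfrak a$ acts on $f$ by operators of order zero, and $\mathfrak n$ annihilates $f$. Commute these components to the right, and note that $j$ derivatives of weight $-1$ transform under $a_t$ by $e^{(\kappa-j)t}$. We find that the derivatives of $\pi_\kappa(g)f$ of order $i\le2$ at $x$ are bounded by a constant times
\[
 \sum_{j\le i}e^{(\re\kappa-j)t}\,|n|^{i-j}\,\norm f_j .
\]
This gives (ii). The exponent $(\re\kappa-j)t+(i-j)(r-t)/2$ is affine in $t$, and it is at most $r\re\kappa$ at $t=\pm r$. This gives (i).

For (iii), the unit ball of $\cB$ and its first horizontal derivatives are equicontinuous, by Chow's theorem. Take for $\Pi$ the average of left translations against a $K$-finite probability density on $K$ concentrated near $e$.

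For (iv), let $x_0\in K$ represent $\xi_{g^{-1}o}$. Choose $v$ with $f_v(x_0)=f(x_0)$ and $|v|\lesssim\norm f_0$. If $x'$ represents $\xi'\in\partial X$, then $(g^{-1}o|\xi')=(t+r)/2$. So $\xi'$ is within $O(e^{-(t+r)/2})$ of $\xi_{g^{-1}o}$, and
\[
 |(f-f_v)(g^{-1}x)|\lesssim e^{kt}e^{-(t+r)/2}\norm f_1\le e^{(k-1)r}\norm f_1 .\qedhere
\]
\end{proof}

For a function $a$ on $\Gamma$, define an operator on $\ell^2(\Gamma;\cB)$ by
\[
 T_\kappa(a)u(x)=\sum_\gamma a(\gamma)\,\pi_\kappa(\gamma)u(x\gamma).
\]
It commutes with left translations. Its norm is at most the norm on $\ell^2(\Gamma)$ of convolution by $|a(\gamma)|\,\norm{\pi_\kappa(\gamma)}$. So if $a(\gamma)=O(e^{-b|\gamma|})$, then $T_\kappa(a)$ is holomorphic in the strip $1<\re\kappa<b-Q/2$, and $T_\kappa$ is multiplicative on such functions. For $a\in\cR$ this strip contains $k$, and $T_k(a)$ restricts on $\ell^2(\Gamma;V)\simeq\ell^2_V$ to the action defined earlier. For $a=\Gr$ the strip is $1<\re\kappa<Q/2$, which is nonempty.

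The next lemma is where the inequality $\delta\le1$ enters a second time.

\begin{lemma}\label{lem:liouville}
Let $n\ge1$ and $u\in\ell^2(\Gamma;\cB)$. If $T_k(\one_e-\mu^{*n})u$ takes values in $V$, then so does $u$.
\end{lemma}
\begin{proof}
Let $L$ be a linear form on $\cB$ that vanishes on $V$ and is continuous for $\norm\cdot_0$. The function $q(x)=L(\pi_k(x)u(x))$ is $\mu^{*n}$-harmonic. By Lemma~\ref{lem:family}(iv), and since $k-1\le Q/2$, we have $\sum_y|q(y)|^2e^{-Q|y|}<\infty$. Hence
\[
 \sum_{j\ge0}\sum_y\mu^{*jn}(x^{-1}y)|q(y)|^2\le\sum_y\Gr(x,y)|q(y)|^2<\infty .
\]
By Jensen's inequality, each inner sum on the left is at least $|q(x)|^2$. So $q=0$. As $L$ is arbitrary, $\pi_k(x)u(x)\in V$ for all $x$, and therefore $u(x)\in V$.
\end{proof}

\subsection{An identity theorem for von Neumann dimension}
We use the subharmonicity of the Fuglede--Kadison determinant, due to Brown \cite{Brown}, in the following form.

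\begin{lemma}\label{lem:identity}
Let $\Omega\subseteq\C$ be open and connected, and let $\Phi_\kappa:\ell^2(\Gamma)^p\to\ell^2(\Gamma)^q$ be a holomorphic family of bounded equivariant operators on $\Omega$. If $\dim_\Gamma\ker\Phi_\kappa\ge d$ on a nonempty open subset, then the same holds on all of $\Omega$.
\end{lemma}
\begin{proof}
Suppose that the inequality fails at $\kappa_0$. Choose a spectral projection $e$ of $|\Phi_{\kappa_0}|$, of trace greater than $p-d$, on whose range $\Phi_{\kappa_0}$ is bounded below. The operator $N_\kappa=e\Phi_{\kappa_0}^*\Phi_\kappa e$ on this range is holomorphic in $\kappa$. It is invertible at $\kappa_0$, and it has nonzero kernel on the given open subset.

For $\varepsilon>0$, writing $N'=\partial_\kappa N$,
\[
 \partial_{\bar\kappa}\partial_\kappa\tr\log(\varepsilon+N^*N)=\varepsilon\tr\bigl((\varepsilon+N^*N)^{-1}N'^*(\varepsilon+NN^*)^{-1}N'\bigr)\ge0 .
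\]
As $\varepsilon\downarrow0$, these subharmonic functions decrease to a limit that is finite at $\kappa_0$, hence subharmonic. But the limit is $-\infty$ on an open set, which is impossible.
\end{proof}

\subsection{Continuation of the Green identity}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Put $\Omega_\varepsilon=\{1<\re\kappa<k+\varepsilon,\ |\operatorname{Im}\kappa|<1\}$. Fix $\varepsilon>0$ such that $\theta=\sup_{\Omega_\varepsilon}|\re\kappa-2|<Q/2$, and such that $\mu$ and the $F_i$ decay with an exponent greater than $Q/2+k+\varepsilon$. This is possible because $Q\ge3$ and $k\le Q/2+1$.

We first reduce to operators between modules of finite dimension. We have $\mu^{*n}\le\Gr\lesssim e^{-Q|\cdot|}$, and $\mu^{*n}\to0$ pointwise. Since $Q-\theta>Q/2$, Lemma~\ref{lem:sums}(c) shows that convolution by $\mu^{*n}e^{\theta|\cdot|}$ tends to zero in norm. Fix $n$ such that this norm is less than $1/(8C_0)$.

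Now consider $S_\kappa=T_\kappa(\mu^{*n})(1-\Pi)$, where $\Pi$ acts pointwise. By Lemma~\ref{lem:family}(i), the terms with $\gamma$ outside a large finite set have total norm less than $1/8$, whatever $\Pi$ is. For the other terms, use Lemma~\ref{lem:family}(ii) and (iii). We find $\Pi$ such that $\norm{S_\kappa}\le1/2$ on $\Omega_\varepsilon$. Put
\[
 F_i'=(\one_e-\mu^{*n})*\Gr*F_i=(\one_e+\mu+\dots+\mu^{*(n-1)})*F_i\in\cR .
\]
For $(y,v)$ in the module $\mathcal E=\ell^2(\Gamma;\Pi\cB)\oplus\ell^2(\Gamma;V)^s$, which has finite dimension, set
\[
 u_\kappa(y,v)=(1-S_\kappa)^{-1}\Bigl(T_\kappa(\mu^{*n})y+\sum_iT_\kappa(F_i')v_i\Bigr).
\]
The solutions $u\in\ell^2(\Gamma;\cB)$ of
\begin{equation}\label{eq:solve}
 T_\kappa(\one_e-\mu^{*n})u=\sum_iT_\kappa(F_i')v_i
\end{equation}
correspond bijectively to the solutions $y$ of $y=\Pi u_\kappa(y,v)$, through $y=\Pi u$ and $u=u_\kappa(y,v)$.

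Take a finite family of tuples $(E,H_1,\dots,H_s)$ as in the statement, and a bounded projection $\varpi:\cB\to V$. Let $\Phi_\kappa$ be the operator on $\mathcal E$ whose components are
\[
 y-\Pi u_\kappa(y,v)\qquad\text{and}\qquad\varpi\Bigl(T_\kappa(E)u_\kappa(y,v)-\sum_iT_\kappa(H_i)v_i\Bigr),
\]
with one component of the second kind for each tuple. It is equivariant, and holomorphic on $\Omega_{\varepsilon'}$ for some $\varepsilon'>0$.

If $\re\kappa<Q/2$, then for every $v$ the function $u=\sum_iT_\kappa(\Gr*F_i)v_i$ solves \eqref{eq:solve}, and it satisfies $T_\kappa(E)u=\sum_iT_\kappa(H_i)v_i$. Thus $\dim_\Gamma\ker\Phi_\kappa\ge s\dim V$ for these $\kappa$. By Lemma~\ref{lem:identity}, the same holds at $\kappa=k$.

The kernels of $\Phi_k$ decrease as the finite family grows, so their intersection still has dimension at least $s\dim V$. For $(y,v)$ in this intersection, $p=u_k(y,v)$ takes values in $V$ by Lemma~\ref{lem:liouville}. We may therefore drop $\varpi$, and $(p,v)$ lies in $\cS$ and satisfies \eqref{eq:solve}. The map $(y,v)\mapsto(p,v)$ is injective because $y=\Pi p$. This finishes the proof.
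\end{proof}

\section{The dimension obstruction}\label{sec:obstruction}

Let $\mu$ be admissible and satisfy \eqref{eq:decay} with $\beta>Q+\delta$, and suppose that $\nu\not\perp\lambda$. By Lemma~\ref{lem:twosided}, the group $\Gamma$ is cocompact.

\subsection{Pairing with the discrete series}
For $\psi\in C^\infty(\partial X)$ and $v\in\ell^2_V$, put $H_\psi v(z)=\sum_\gamma H_\psi(\gamma^{-1}z)v(\gamma)$. As $H_\psi$ is fast, this defines a bounded equivariant operator $\ell^2_V\to L^2_V$. Likewise $B$ is bounded from $\ell^2_V$ to $L^2_V$. Using the duality between $W$ and $V$, define
\[
 \Psi_\psi:\ell^2_V\longrightarrow\cD^*,\qquad \Psi_\psi(v)(w)=\int_X\langle w,H_\psi v\rangle .
\]

\begin{lemma}\label{lem:dense}
The images of the operators $\Psi_\psi$ span a dense subspace of $\cD^*$.
\end{lemma}
\begin{proof}
Testing on functions $v$ supported at $e$, it suffices to show that the closed subspace $\cD_1=\{w\in\cD:\int wH_\psi=0\text{ for all }\psi\}$ is zero.

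Given $g\in G$ and $\psi$, let $\psi'\lambda$ be the image of $\psi\lambda$ under $g^{-1}$. Proposition~\ref{prop:H} gives $\int(g\cdot w)H_\psi=g\int wH_{\psi'}$ for $w$ in the span of the translates of $w_0$. By continuity this holds for all $w\in\cD$. So $\cD_1$ is $G$-invariant. By the same proposition it does not contain $w_0$. Since $\cD$ is irreducible, $\cD_1=0$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $\psi_1,\dots,\psi_s\in C^\infty(\partial X)$, and let $u_i,F_i$ be the associated functions from Section~\ref{sec:lifts}. Define $\cS$ as in Proposition~\ref{prop:twist} for the functions $F_i^\flat(\gamma)=F_i(\gamma^{-1})$. Then $\sum_i\Psi_{\psi_i}(v_i)=0$ for every $(p,v_1,\dots,v_s)\in\cS$.
\end{lemma}
\begin{proof}
For $z\in X$, put $E_z(x)=(\Delta B)(z,x)$ and $H_{i,z}(\gamma)=H_{\psi_i}(\gamma^{-1}z)$. These functions belong to $\cR$. Lemma~\ref{lem:glue} gives $(\Gr*F_i^\flat)(x^{-1}\gamma)=u_i(\gamma^{-1}x)$. By the invariance of $\Delta B$,
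\[
 (E_z*\Gr*F_i^\flat)(\gamma)=\sum_x(\Delta B)(z,x)\,u_i(\gamma^{-1}x)=H_{i,z}(\gamma).
\]
Hence $E_zp=\sum_iH_{i,z}v_i$. Evaluating at $e$ and letting $z$ vary, we obtain the identity
\[
 \Delta(Bp)=\sum_iH_{\psi_i}v_i\qquad\text{in }L^2_V .
\]
Pair it with $w\in\cD$. The left side gives $\int\langle\Delta w,Bp\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $v(X)=\dim V/c(X)$, and suppose that $\nu\not\perp\lambda$. Then $\Gamma$ is cocompact, so its covolume exceeds $v(X)$. By \eqref{eq:AS}, we have $\dim_\Gamma\cD>\dim V$.

By Lemma~\ref{lem:dense}, we can choose $\psi_1,\dots,\psi_s$ such that the operator $\Psi(v_1,\dots,v_s)=\sum_i\Psi_{\psi_i}(v_i)$ has an image whose closure has dimension greater than $\dim V$. Thus $\dim_\Gamma\ker\Psi<(s-1)\dim V$. By Lemma~\ref{lem:vanish}, we have $\cS\subseteq\ell^2_V\oplus\ker\Psi$, whence $\dim_\Gamma\cS<s\dim V$. This contradicts Proposition~\ref{prop:twist}.
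\end{proof}

\begin{remark}
The argument uses only $\beta>Q$ when $\Gamma$ is not cocompact. In that case Lemma~\ref{lem:twosided} gives singularity in every rank one space.
\end{remark}

\subsection{Finitely supported measures}
We use the following result of Boschheidgen and Jaikin-Zapirain \cite[Theorem~1.1]{BJ}, which answers a question of L\"uck. Let $\Gamma$ be a sofic group and $\sigma$ a complex representation of $\Gamma$ of finite dimension $d$. For $a=\sum a(\gamma)\gamma\in\C[\Gamma]$, the von Neumann rank of the matrix $\sum a(\gamma)\sigma(\gamma)\gamma$ is $d$ times that of $a$.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that $\nu\not\perp\lambda$. The group $\Gamma$ is finitely generated and linear, hence residually finite, hence sofic. By Lemma~\ref{lem:dense}, we may choose $\psi$ with $\Psi_\psi\ne0$. Apply Proposition~\ref{prop:twist} as in Lemma~\ref{lem:vanish}, with $s=1$.

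The element $\one_e-\mu^{*n}$ belongs to $\C[\Gamma]$. It is invertible on $\ell^2(\Gamma)$, since its Green function is at most $\Gr$. By the theorem just quoted, it is injective on $\ell^2_V$. Therefore $(p,v)\mapsto v$ is injective on the module of dimension at least $\dim V$ given by the second part of Proposition~\ref{prop:twist}. Its image is then dense in $\ell^2_V$. Lemma~\ref{lem:vanish} gives $\Psi_\psi=0$, a contradiction.
\end{proof}

\end{document}
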